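# From Expectation to Certainty: Incremental Construction of Voronoi Diagrams, Faces and Polytopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Randomized incremental construction computes Voronoi diagrams, unions, faces of arrangements and polytopes within an expected time bound due to Clarkson and Shor. We show that this bound can be attained deterministically, with only a constant-factor loss, for every planar diagram of semi-algebraic sites and for polytopes in every fixed dimension. For example, a face in an arrangement of $n$ segments can be computed in $O(n\alpha(n)\log n)$ deterministic time, and a face among algebraic arcs in $O(\lambda_{s+2}(n)\log n)$ deterministic time.

We also show that the random order itself does not attain the bound with high probability, and we determine by how much it misses. For any structure of linear size, the work is $O(n\log n+nt^2/\log t)$ with probability $1-e^{-t}$. This is tight for planar Delaunay triangulations.

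## 1. Introduction

**Informal description of the problem.** A map tells every resident of a city which store to use. One way to draw it is to add the stores one at a time and repair the map after each. A bad order forces us to redraw the whole map again and again, so we shuffle the stores first. Backward analysis then shows that the work is small on average. The method works for almost any notion of "best store", and for many problems it is the fastest one known. We ask two questions about it. How unlucky can the shuffle be? Can the same running time be had with no shuffle at all?

**Backward analysis and tail estimates.** Clarkson and Shor [CS89] bounded the expected work of the method in a general framework. Clarkson, Mehlhorn and Seidel [CMS93] gave tail estimates for its space, and Mehlhorn, Sharir and Welzl [MSW93] for its time on segments with many crossings.

In their study of Voronoi diagrams of Pareto optima, Chang, Har-Peled and Raichel [CHR16] showed that backward analysis holds with high probability when each step contributes an indicator variable. This does not cover the total work, since one step can rebuild everything. Sen [Sen19] revisited the total work with martingales and described the general question as unresolved. He showed that trapezoidal maps can cost $\Omega(n\log n\log\log n)$ with polynomially small probability.

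**Derandomization.** The standard deterministic substitute for a random sample is a hierarchy of nets. It loses a constant factor per level, and hence a polylogarithmic or $n^{\varepsilon}$ factor overall.

This loss has been removed one problem at a time. Chazelle [Cha93] removed it for convex hulls, by conditional expectations evaluated on $\varepsilon$-approximations (see also [BCM99]). Planar separators were used to remove it for certain lower envelopes [Ram97], for arrangements of curves [AGR00], and for shallow cuttings of planes [CT16]. For other basic problems, such as computing one face of an arrangement, the best deterministic bounds we know of remain worse than the randomized ones [GSS89, AGR95, CEGSS93, BDS95].

### 1.1. Our contributions

**Conceptual contribution.** A deterministic sample need not imitate a random one closely. Suppose all subsets of the input define small structures. Then the size of the structure takes care of itself, and the sample only has to keep most conflict lists short. This is a weighted hitting problem that can be solved in linear time. Errors made in one round are repaired in the next and do not compound.

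**Technical contribution.**

(A) **Derandomization without loss.** One algorithm attains the Clarkson–Shor bound for all planar diagrams of semi-algebraic sites (Theorem 6.1). Regions may be disconnected, the complexity may be superlinear, and one may ask for a single face only. Some consequences follow, with the best earlier bounds known to us.

| Problem | Earlier deterministic time | This paper |
|---|---|---|
| A face among $n$ segments | $O(n\alpha(n)^2\log n)$ [AGR95] | $O(n\alpha(n)\log n)$ |
| A face among $n$ arcs, any two meeting at most $s$ times | $O(\lambda_{s+2}(n)\log^2 n)$ [GSS89] | $O(\lambda_{s+2}(n)\log n)$ |
| Union of $n$ pseudo-disks | $O(n\log^2 n)$ [KLPS86] | $O(n\log n)$ |
| Any planar Voronoi diagram of linear size on all subsets | $O(n\log n)$ for special classes [Ram97] | $O(n\log n)$ |

Here $\alpha$ is the inverse Ackermann function and $\lambda_s$ is the Davenport–Schinzel function.

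(B) **Polytopes.** The same method attains the Clarkson–Shor bound for intersections of halfspaces in any fixed dimension. Chazelle's theorem is the worst-case instance of this result, and it gets a short proof.

(C) **The exact tail of the random order.** We prove a tail bound for all configuration spaces (Theorem 3.4), and a matching lower bound for Delaunay triangulations (Theorem 3.5). For structures of linear size, the high-probability cost is $\Theta(n\log^2 n/\log\log n)$ in the worst case.

**Outline.** Section 2 gives the definitions. Section 3 analyzes the random order and is independent of the later sections. Section 4 shows how to choose a sample deterministically. Section 5 uses this sample to carry out one round of the construction. Section 6 proves the main result.

## 2. Problem definition and preliminaries

Throughout, $S$ is a set of $n$ objects. The structure defined by any $r\ge1$ of them has size at most $f(r)$, where $f$ is nondecreasing, $f(r)\ge r$, and $f(2r)=O(f(r))$. The *Clarkson–Shor bound* is
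$$\mathcal E(n)=\sum_{j=0}^{\lceil\log_2 n\rceil}F_j,\qquad\text{where } F_j=\frac{n}{2^j}\,f(2^j).$$
It is $O(f(n)\log n)$ if $f(r)/r$ is nondecreasing up to a constant factor. It is $O(f(n))$ if $f(r)/r^{1+\varepsilon}$ is nondecreasing for some $\varepsilon>0$.

We use the real RAM, in which algebraic computations on a constant number of objects take constant time. As is customary, the input is in general position.

### 2.1. Configuration spaces

A *configuration* $\sigma$ has a defining set $D(\sigma)\subseteq S$ and a disjoint conflict set $K(\sigma)\subseteq S$. We assume $1\le|D(\sigma)|\le b$ for a constant $b$. For $R\subseteq S$, let
$$\mathcal T(R)=\{\sigma \mid D(\sigma)\subseteq R,\ K(\sigma)\cap R=\emptyset\},$$
and assume $|\mathcal T(R)|\le f(|R|)$.

Let $s_1,\dots,s_n$ be a uniformly random order of $S$, and let $S_i=\{s_1,\dots,s_i\}$. The *work* is
$$W=\sum_{\sigma\in\bigcup_i\mathcal T(S_i)}\bigl(1+|K(\sigma)|\bigr).$$
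This is the standard cost measure of the conflict-graph and history-graph algorithms. Its expectation is $O(\mathcal E(n))$ [CS89].

### 2.2. Planar diagrams

A *site* is described by a constant number of reals, one of which is its index. A fixed semi-algebraic function $\delta(s,z)\in[-\infty,+\infty]$ gives the distance from a site $s$ to a point $z\in\mathbb R^2$.

The site $s$ *beats* $s'$ at $z$ if $\delta(s,z)<\delta(s',z)$, with ties broken by index. It *blocks* $z$ if $\delta(s,z)=-\infty$, and the set it blocks is closed. A dummy site with distance $+\infty$ and the smallest index is always present.

**Definition 2.1.** Fix a *marker* $M$, a semi-algebraic set of constant complexity. For $R\subseteq S$, a point is *free* if no site of $R$ blocks it. Its *owner* is then the site that beats all others there. Let $U(R)$ be the union of the components of the free set that meet $M$. The *diagram* $V(R)$ is the subdivision of $U(R)$ into maximal connected regions with one owner.

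With finite distances and $M=\mathbb R^2$, this is a generalized Voronoi diagram. With $\delta=-\infty$ on an obstacle and $+\infty$ elsewhere, it is the complement of a union. If the obstacles are arcs and $M$ is a point, it is one face of their arrangement.

Each edge of $V(R)$ lies on a *curve* determined by at most two sites: the boundary of the set where one site beats another, or of the set that one site blocks. Edges are cut into $x$-monotone pieces, which changes the size by a constant factor. We assume that $V(R)$ has at most $f(|R|)$ vertices, edges and faces. General position means, in particular, that the curves involving a site outside $R$ meet the edges of a subdivision defined by $R$ only by crossing them.

### 2.3. Polytopes

Here the sites are halfspaces in $\mathbb R^d$, for fixed $d$. Let $P(R)$ be the intersection of $R$ with a fixed, possibly symbolic, bounding simplex. We assume that $P(R)$ is nonempty and simple, and has at most $f(|R|)$ vertices.

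## 3. The tail of the random order

### 3.1. Two kinds of bad luck

The structure may be rebuilt unusually often, or its conflict sets may be unusually large. We control the first by exposing the order backward, and the second by exposing it forward.

*Phase $j$* consists of the steps $i\le n$ with $2^{j-1}<i\le2^j$. Put
$$C_i=\sum_{\sigma\in\mathcal T(S_i)}(1+|K(\sigma)|).$$
Let $X_i\in[0,1]$ be the fraction of this sum contributed by configurations with $s_i\in D(\sigma)$, with $X_i=0$ if the sum is empty. These are exactly the configurations created in step $i$. Define
$$A_j=\sum_{i\in\text{phase }j}X_i,\qquad B_j=\max_{i\in\text{phase }j}\frac{C_i}{16F_j}.$$
Then
$$W=\sum_i X_iC_i\le16\sum_jF_jA_jB_j. \tag{3.1}$$

**Lemma 3.1.** *Let $U_j=\frac12A_j\ln(e+A_j)$. Conditioned on the sequence inserted after phase $j$, we have $\mathbf E[e^{U_j}]=O(1)$.*

*Proof.* Given $s_{i+1},\dots,s_n$, the object $s_i$ is uniform in the known set $S_i$. Hence $\mathbf E[X_i]\le b/i$, and by convexity $\mathbf E[e^{\lambda X_i}]\le1+(e^\lambda-1)b/i$ for $\lambda\ge0$.

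The sum of $1/i$ over a phase is at most $1$. Exposing the phase backward gives $\mathbf E[e^{\lambda A_j}]\le\exp(b(e^\lambda-1))$. Thus $\Pr[A_j\ge x]\le(eb/x)^x$ for $x\ge b$, which implies the claim. ∎

The next lemma is a conditional form of the exponential decay lemma of Chazelle and Friedman [CF90].

**Lemma 3.2.** *Conditioned on the first $\lfloor2^{j-2}\rfloor$ objects, we have $\mathbf E[e^{B_j}]=O(1)$.*

*Proof.* Let $r=2^{j-2}$, so that $r<n/2$. If $r<2b$ then $B_j=O(1)$ always, so assume $r\ge2b$.

The number $C_i/(16F_j)$ is the average of the numbers $(1+|K(\sigma)|)r/(4n)$, for $\sigma\in\mathcal T(S_i)$, padded with zeros to $f(2^j)$ terms. By convexity,
$$e^{B_j}\le1+\frac{e^{1/8}}{f(2^j)}\sum_\sigma e^{|K(\sigma)|r/(4n)}, \tag{3.2}$$
where the sum is over the configurations present at some step of phase $j$.

Fix $R_0=S_r$ and a configuration $\sigma$ with $K(\sigma)\cap R_0=\emptyset$. Let $u=|D(\sigma)\setminus R_0|$ and $\kappa=|K(\sigma)|$. For $\sigma$ to be present in the phase, two things must happen.

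- Its $u$ missing defining objects arrive in the next $3r$ steps. This has probability at most $(6r/n)^u$.
- No object of $K(\sigma)$ arrives in the next $r$ steps. Given the positions of the defining objects, at least $r/2$ of these steps remain, so this has probability at most $e^{-\kappa r/(2n)}$.

For comparison, let $Q$ contain each object of $S\setminus R_0$ independently with probability $p=r/(8n)$. Then
$$\Pr[\sigma\in\mathcal T(R_0\cup Q)]=p^u(1-p)^\kappa\ge\Bigl(\frac r{8n}\Bigr)^ue^{-\kappa r/(4n)}.$$
So the expectation of the sum in (3.2) is at most
$$48^b\,\mathbf E|\mathcal T(R_0\cup Q)|\le48^b\,\mathbf E f(r+|Q|)=O(f(r)).$$
The last step uses the doubling property of $f$ and the fact that $|Q|$ is binomial with mean at most $r/8$. ∎

Let $g(u)=u^2/\ln(e+u)$.

**Lemma 3.3 (Proof in Appendix A).** *Let $U_1,U_2,\dots$ be a finite sequence of nonnegative random variables with $\mathbf E[e^{U_j}\mid U_1,\dots,U_{j-1}]=O(1)$, and let $F_j>0$ be fixed weights. For $t\ge1$, with probability at least $1-2e^{-t}$,*
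$$\sum_jF_j\,g(U_j)=O\Bigl(\sum_jF_j+g(t)\max_jF_j\Bigr).$$

**Theorem 3.4.** *For every configuration space and every $t\ge2$, with probability at least $1-e^{-t}$,*
$$W=O\Bigl(\mathcal E(n)+\frac{t^2}{\log t}\max_jF_j\Bigr).$$
*For $f(r)=O(r)$ this is $O(n\log n+nt^2/\log t)$.*

*Proof.* If $A_j\le B_j/\ln(e+B_j)$, then $A_jB_j\le g(B_j)$. Otherwise $B_j=O(A_j\ln(e+A_j))$, and so $A_jB_j=O(g(U_j))$. By (3.1),
$$W=O\Bigl(\sum_jF_j\bigl(g(U_j)+g(B_j)\bigr)\Bigr).$$
Apply Lemma 3.3 three times, with $t+2$ in place of $t$. The first application is to the $U_j$ in decreasing order of $j$, using Lemma 3.1. The other two are to the $B_j$ with $j$ even and with $j$ odd, in increasing order, using Lemma 3.2. ∎

### 3.2. A matching example

For Delaunay triangulations, a configuration is a triangle. Its conflict set consists of the points inside its circumcircle.

**Theorem 3.5.** *For every large $n$ divisible by $4$ there is a set of $n$ points in the plane with the following property. For $t_0\le t\le n/4$, where $t_0$ is a constant, $W=\Omega(n\log n+nt^2/\log t)$ with probability at least $e^{-t}$.*

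*Proof.* We use the familiar arrangement of points on two perpendicular lines. Place $n/2$ points $(0,y)$ with $0<y<1$, and $n/2$ points $(x,0)$ with $x>1$.

The circle through $(0,y)$, $(0,y')$ and $(x,0)$ meets the $x$-axis again at $yy'/x<1$. So it encloses exactly the $y$-points between $y$ and $y'$ and the $x$-points to the left of $x$. These conditions are strict, and they survive a perturbation into general position. In any subset, therefore, the leftmost $x$-point forms a Delaunay triangle with every two consecutive $y$-points.

Let $u=\lfloor t/4\rfloor$ and $v=\lfloor t/(4\ln t)\rfloor$. Consider the event that the first $u$ insertions are $y$-points, and the next $v$ are among the $n/4$ rightmost $x$-points and arrive from right to left. Its probability is at least $4^{-u}8^{-v}/v!\ge e^{-t}$. Each of these $v$ insertions creates $u-1$ triangles with at least $n/4$ conflicts each. Hence $W=\Omega(nt^2/\log t)$.

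For the other term, note that with constant probability the order begins with an $x$-point, followed by $y$-points from the lowest and the highest quarter. Each later $y$-point between these two creates triangles that conflict with all uninserted points of the gap it splits. So $W$ is at least the total depth of a binary search tree on $n/4$ points, which is $\Omega(n\log n)$. ∎

Taking $t=\Theta(\log n)$ gives the high-probability cost $\Theta(n\log^2n/\log\log n)$. Likewise, for a large constant $C$, the worst-case probability that $W>Cn\log n$ is $\exp(-\Theta(\sqrt{\log n\log\log n}))$.

**Remark.** One version of [GS21] states, as Corollary 5, that the history of a Delaunay triangulation has size $O(n)$ with probability $1-e^{-n}$. The example contradicts this. For any constant $v$, with constant probability the $v$ leftmost $x$-points arrive in the second half of the order, from right to left, and each creates $\Omega(n)$ triangles.

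## 4. Sampling without coins

A *range* is a set of sites of the form $\{s\mid(s,w)\in\mathcal A\}$, where $\mathcal A$ is a fixed semi-algebraic set and $w$ is a parameter vector. Below, $w$ describes a cell, and the range is its conflict set.

### 4.1. Test sets

We first replace the large ranges by a few explicit sets. Such families are known as Mnets [MR17, DGM19]. We need a fast deterministic construction.

**Lemma 4.1.** *There is a constant $a_0$ with the following property. Given a set $K$ of sites, $k\ge1$ and a positive $\theta\ge|K|/k$, one can compute $O(k^{a_0})$ subsets of $K$, called* test sets, *in time $O(k^{a_0}(|K|+1))$. Each has size at least $\theta/2$, and every range with at least $\theta$ sites of $K$ contains one of them.*

*Proof.* Map each site to the vector of its monomials of bounded degree. Every range becomes a Boolean combination of $O(1)$ halfspaces in some fixed dimension $d'\ge2$.

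We use Matoušek's partition theorem [Mat92]. For $r\le\sqrt{|K|}$, it splits $K$ into $O(r)$ classes of size $O(|K|/r)$, in $O(|K|\log r)$ deterministic time. Each class is enclosed in a relatively open simplex. Any hyperplane crosses (meets without containing) only $O(r^{1-1/d'})$ of these simplices.

Take $r=\lceil(Ck)^{d'}\rceil$ for a large constant $C$. If $r>\sqrt{|K|}$, use singleton classes instead, which are never crossed.

For a parameter $w$, let $B(w)$ be the union of the classes whose simplices lie in its lifted range. Every other site of $K$ in the range belongs to a crossed simplex. There are $O(|K|/r^{1/d'})\le\theta/2$ such sites.

The set $B(w)$ is determined by $k^{O(1)}$ semi-algebraic conditions on $w$, each of constant complexity. Since $w$ has constant dimension, there are $k^{O(1)}$ possible outcomes, and they can be listed in $k^{O(1)}$ time [BPR06]. Output the sets $B(w)$ of size at least $\theta/2$. ∎

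### 4.2. One sample for many lists

Fix an integer $a\ge \max(a_0,1)$, a large constant $\Lambda$, and a scale $m\ge\Lambda$. The input is a collection of *groups*. A group $\Gamma$ has a list $K(\Gamma)\subseteq S$ and a *size* $k(\Gamma)\ge1+|K(\Gamma)|/m$. Each group is declared to be of one of two kinds:

- *heavy*, in which case $k(\Gamma)>\Lambda^2$;
- *light*, in which case $k(\Gamma)\le\Lambda^{11a}$.

Some light groups of size at most $\Lambda^2$ are *special*. We are also given a number $\Phi$ with
$$\#\text{groups}\le\Phi,\qquad\sum_{\Gamma\text{ heavy}}k(\Gamma)^{4a}\le\Phi,\qquad\#\text{special groups}\le\Phi/\Lambda^{4a}. \tag{4.1}$$

For $Q\subseteq S$, let $\ell(\Gamma)$ be the largest number of sites of $K(\Gamma)$ in a range disjoint from $Q\cap K(\Gamma)$. Put
$$y(\Gamma)=k(\Gamma)+|Q\cap K(\Gamma)|,\qquad\xi(\Gamma)=1+2\ell(\Gamma)/m.$$
A group is *settled* if it is light and $\xi(\Gamma)\le3$. In the application, $y^a$ bounds the number of new cells in a group, and $\xi$ bounds their sizes at scale $m/2$.

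**Lemma 4.2.** *In $O(n+m\Phi)$ deterministic time one can compute $Q\subseteq S$ such that*

1. *$|Q|\le3\Lambda n/m$;*
2. *$\sum_\Gamma k(\Gamma)\,y(\Gamma)^a=O(\Phi)$;*
3. *$\displaystyle\sum_{\Gamma\text{ special}}y(\Gamma)^a+\sum_{\Gamma\text{ not settled}}y(\Gamma)^a\xi(\Gamma)^{4a}\le C_0\Phi/\Lambda$.*

*The constant $C_0$ does not depend on $\Lambda$. The constants in the running time and in (2) may.*

*Proof.* Compute test sets for each group by Lemma 4.1, with $\theta=m$ for a light group and $\theta=m\sqrt k$ for a heavy one. By (4.1), $\sum_\Gamma k^{a+1}=O(\Phi)$, so this takes $O(m\Phi)$ time.

If $Q$ hits all test sets of $\Gamma$, then $\ell(\Gamma)<\theta$. In that case a light group is settled, and a heavy group has $\xi\le3\sqrt k$. In every case $\xi\le2k$. Hence the left side of (3) is at most $3^{4a}Y$, where
$$Y=\sum_{\Gamma\text{ special}}y^a+\sum_{\Gamma\text{ heavy}}y^ak^{2a}+\sum_\Gamma\ \sum_{B\text{ test set of }\Gamma}y^ak^{4a}\,\mathbf 1[Q\cap B=\emptyset].$$

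**A random sample.** Let $Q$ contain each site independently with probability $p=\Lambda/m$. Until the bound on $\mathbf E[Y]$ is complete, hidden constants do not depend on $\Lambda$.

The variable $|Q\cap K(\Gamma)|$ is binomial with mean at most $\Lambda k$, so $\mathbf E[y^a]=O((\Lambda k)^a)$. The same bound holds conditioned on $Q$ missing a test set. We bound the three sums in turn.

- A special group contributes $O(\Lambda^{3a})$ to the first sum, for a total of $O(\Phi/\Lambda^a)$.
- A heavy group contributes $O(\Lambda^ak^{3a})=O(k^{4a}/\Lambda^a)$ to the second, since $k>\Lambda^2$. The total is again $O(\Phi/\Lambda^a)$.
- A test set is missed with probability at most $e^{-\Lambda\theta/(2m)}$. So a group contributes $O(\Lambda^ak^{6a}e^{-\Lambda\theta/(2m)})$ to the third sum. For a light group this is $\Lambda^{O(1)}e^{-\Lambda/2}=O(1/\Lambda)$. For a heavy group it is $O(\Lambda^ak^{6a}e^{-\Lambda\sqrt k/2})=O(1/\Lambda)$.

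Thus $\mathbf E[Y]=O(\Phi/\Lambda)$.

Let $Y'$ be the sum in (2). Then $\mathbf E[Y']=O(\Phi)$, with a constant depending on $\Lambda$. The variable
$$\Psi=\frac{|Q|}{\mathbf E|Q|}+\frac{Y'}{\mathbf E[Y']}+\frac{Y}{\mathbf E[Y]}$$
has mean at most $3$, where a term with zero denominator is omitted. Any outcome with $\Psi\le3$ satisfies the lemma.

**Removing the randomness.** We use the method of conditional expectations [Rag88]. Decide the sites one at a time, never increasing the conditional expectation of $\Psi$.

For each group, maintain its numbers of chosen and undecided sites. For each test set, maintain its number of undecided sites and whether it has been hit. These counters give the conditional expectation of any term in constant time. Indeed, it is either zero, or a binomial moment of constant order times a known coefficient and a power of $1-p$. The powers are tabulated in advance.

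Deciding a site affects $O(k(\Gamma)^a)$ terms for each group whose list contains it. The total time is $O(n+\sum_\Gamma|K(\Gamma)|\,k(\Gamma)^a)=O(n+m\Phi)$. ∎

## 5. Refining a scaffold

### 5.1. Definitions

A *scaffold* for $R$ is a decomposition of the current structure into simple cells, each stored with its conflict list.

For polytopes, it is a triangulation of $P(R)$ with no new vertices. The list $K(\Delta)$ of a simplex consists of the halfspaces that do not contain it.

For planar diagrams, it is a subdivision of $U(R)$ into *trapezoids*, each with a single owner, stored as a planar map. A trapezoid is bounded by at most two $x$-monotone arcs of curves and at most two vertical sides. Each vertical side lies on a line through a point where two curves meet, or through an endpoint of a monotone piece of a curve. So a trapezoid is described by $O(1)$ sites. Its list $K(\Delta)$ consists of the sites that beat its owner somewhere in $\Delta$.

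In both cases $K(\Delta)\cap R=\emptyset$. At scale $m$, the *size* of a cell and the *weight* of the scaffold are
$$k(\Delta)=1+\frac{|K(\Delta)|}m,\qquad\Phi=\sum_\Delta k(\Delta)^{4a}.$$
The integer $a$ is chosen large enough for Lemma 4.1 and for the brute-force steps below. It is fixed before $\Lambda$.

**Lemma 5.1.** *There are constants $\Lambda$ and $C$ with the following property. Let $m\ge\Lambda$, and suppose a scaffold for $R$ has weight $\Phi$ at scale $m$. Then one can compute a set $Q$ with $|Q|\le3\Lambda n/m$, and a scaffold for $R'=R\cup Q$ whose weight $\Phi'$ at scale $m/2$ satisfies*
$$\Phi'\le C\,f(|R'|+1)+\Phi.$$
*The algorithm is deterministic and takes $O(n+m(\Phi+\Phi'))$ time.*

The coefficient of $\Phi$ is what matters here. Refining each cell on its own would multiply $\Phi$ by a large constant in every round.

We prove the lemma first for polytopes, where the argument is shorter. Write $f'=f(|R'|+1)$.

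### 5.2. Polytopes

Make every simplex a group, heavy if $k(\Delta)>\Lambda^2$ and light otherwise. No group is special. The ranges are the sets $K(v)$ of halfspaces that do not contain a point $v$. Choose $Q$ by Lemma 4.2.

**The new vertices.** A vertex $v$ of $P(R')$ lies in some old simplex $\Delta$, and then $K(v)\subseteq K(\Delta)$. Each hyperplane defining $v$ either comes from $Q\cap K(\Delta)$, or is one of the $O(1)$ facet hyperplanes of $P(R)$ through a vertex of $\Delta$.

Try all $d$-tuples of these hyperplanes. Keep the intersection points that lie in $\Delta$ and in all halfspaces of $Q\cap K(\Delta)$. This finds the $O(y^a)$ new vertices in $\Delta$. Their lists are found by scanning $K(\Delta)$. By Lemma 4.2(2), the total time is $O(m\Phi)$.

Since $P(R')$ is simple, its faces correspond to the subsets of the $d$-tuples that define its vertices. Radix sort removes duplicates and builds the face lattice in $O(n+\Phi)$ time.

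**The new triangulation.** As in [Cha93], order the vertices by $|K(v)|$, and triangulate each face recursively by coning from its first vertex.

Each simplex arises from a flag of faces, beginning at some vertex $v$. All vertices of that simplex are no later than $v$ in the order. Its list is the union of their lists, so it has at most $(d+1)|K(v)|$ sites. A vertex begins $d!$ flags. Therefore
$$\Phi'=O\Bigl(\sum_v\bigl(1+2|K(v)|/m\bigr)^{4a}\Bigr),$$
and the new lists are assembled in $O(m\Phi')$ time.

**The weight.** Each $K(v)$ is a range disjoint from $Q$. So a vertex in $\Delta$ contributes at most $\xi(\Delta)^{4a}$ to the sum. The vertices in settled groups contribute at most $3^{4a}f'$ together. By Lemma 4.2(3), the others contribute $O(\Phi/\Lambda)$. The constants in these weight estimates do not depend on $\Lambda$, so a large $\Lambda$ proves the lemma. ∎

### 5.3. Planar diagrams

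**The difficulty.** The conflict list of a trapezoid is not determined by its corners. A new trapezoid may stretch across many old ones and collect a few conflicts from each, and no local test detects this. Keeping all the old boundaries would prevent it, but would bring back the constant loss per round.

**Fences.** We keep a small fraction of the old boundaries, selected by a planar separator. The use of separators to limit such losses comes from [Ram97, AGR00, CT16]. Here all the resulting pieces share one sample, so that the bound $f$ applies to them jointly.

*Proof of Lemma 5.1 for planar diagrams.* Let $N\le\Phi$ be the number of old trapezoids. Two of them are adjacent if they share a free boundary arc. This graph is planar.

For any $h$, a planar graph on $N$ vertices has a set of $O(N/\sqrt h)$ vertices whose removal leaves components of at most $h$ vertices. Such a set can be found in linear time [Fre87, Goo95]. Take $h=\Lambda^{9a}$. For large $\Lambda$, the separator has at most $N/\Lambda^{4a}$ trapezoids.

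A trapezoid is a *fence* if it is in the separator or has $k(\Delta)>\Lambda^2$. Form groups as follows.

- A fence with $k(\Delta)>\Lambda^2$ is a heavy group.
- Any other fence is a special light group.
- Each component that remains after the fences are removed is a light group. Its list is the union of the lists of its trapezoids. Its size is the sum of their sizes, which is at most $\Lambda^{9a+2}\le\Lambda^{11a}$.

These groups satisfy (4.1). Choose $Q$ by Lemma 4.2, where the ranges are the conflict sets of trapezoids with owners.

**The new scaffold.** Cut the regions of $V(R')$ along the boundaries of the fences, and call the resulting connected pieces *faces*. All other old boundaries are forgotten.

A *corner* of a face is a point where its boundary is not locally a single $x$-monotone arc of one curve or a single vertical segment. Decompose each face into trapezoids by drawing vertical segments from its own corners. These trapezoids have the form required in Section 5.1, because a corner either lies on an old vertical side or is determined by at most two curves.

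A face is connected, is free, and crosses no fence boundary. So it lies in the area of a single group $\Gamma$.

At a point of an old trapezoid $\Delta$, only sites of $Q\cap K(\Delta)$ can replace the owner or block the point. Hence the faces in $\Gamma$ are determined by its at most $k(\Gamma)$ trapezoids and by $Q\cap K(\Gamma)$. Brute force computes them and their trapezoids in $O(y(\Gamma)^a)$ time. In particular, $\Gamma$ contains $O(y(\Gamma)^a)$ new trapezoids.

A site that beats the new owner at a point also beats the old one. So a new trapezoid $\sigma$ in $\Gamma$ has $K(\sigma)\subseteq K(\Gamma)$, and a scan of $K(\Gamma)$ finds its list. By Lemma 4.2(2), all of this takes $O(m\Phi)$ time.

**Gluing.** Each side of an old trapezoid carries the sorted list of old edges on it. Along the boundary of each group, merge these lists with the sorted sides of the new trapezoids. For every old edge between two groups, this gives the new trapezoids on its two sides in order. One more merge gives their adjacencies.

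The local computation may also produce components of the free set that no longer meet $M$. A graph search from the trapezoids that meet $M$ identifies $U(R')$, and we discard the rest. Gluing and searching take $O(N+\sum_\Gamma y(\Gamma)^a)=O(\Phi)$ time.

**The weight.** From here on, hidden constants do not depend on $\Lambda$.

The number $N'$ of remaining trapezoids is at most proportional to the complexity of the overlay of $V(R')$ with the fence boundaries. A vertex of this overlay is a vertex of $V(R')$, a corner of a fence, or a point where an edge of $V(R')$ enters a fence. A fence $\Gamma$ accounts for $O(y(\Gamma)^a)$ vertices of the last two kinds. Every fence is special or heavy, and heavy groups are not settled. So Lemma 4.2(3) gives
$$N'=O\Bigl(f'+\sum_{\Gamma\text{ fence}}y(\Gamma)^a\Bigr)=O(f'+\Phi/\Lambda).$$

The list of a new trapezoid in $\Gamma$ is a range disjoint from $Q$. Its size at scale $m/2$ is therefore at most $\xi(\Gamma)$. Using Lemma 4.2(3) once more,
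$$\Phi'\le3^{4a}N'+O\Bigl(\sum_{\Gamma\text{ not settled}}y(\Gamma)^a\xi(\Gamma)^{4a}\Bigr)=O(f'+\Phi/\Lambda).$$
A large $\Lambda$ proves the lemma. ∎

## 6. The main result

It remains to repeat the refinement until the conflict lists are short.

**Theorem 6.1.** *Let $S$ be a set of $n$ sites of a planar diagram (Section 2.2), or of $n$ halfspaces in a fixed dimension (Section 2.3). Suppose that any $r$ of them define a structure of size at most $f(r)$. Then $V(S)$, respectively $P(S)$, can be computed deterministically in time*
$$O(\mathcal E(n))=O\Bigl(\sum_{j=0}^{\lceil\log_2n\rceil}\frac n{2^j}\,f(2^j)\Bigr).$$
*The algorithm need not know $f$.*

*Proof.* Start with $R_0=\emptyset$ and a single cell, which is the plane or the bounding simplex. Its weight $\Phi_0$ at scale $m_0=n$ is $O(1)$.

Let $m_j=n/2^j$, and apply Lemma 5.1 as long as $m_j\ge\Lambda$. After $j$ rounds, the sample has size
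$$|R_j|\le\sum_{i<j}3\Lambda2^i=O(2^j).$$
Hence $\Phi_j\le\Phi_{j-1}+O(f(2^j))$, and so $\Phi_j=O(\sum_{i\le j}f(2^i))$. The total time of the rounds is
$$O\Bigl(\sum_j(n+m_j\Phi_j)\Bigr)=O\Bigl(n\log n+\sum_if(2^i)\sum_{j\ge i}\frac n{2^j}\Bigr)=O(\mathcal E(n)).$$

When $m_j<\Lambda$, run the local construction of Section 5 once more, with $Q=S$ and with every cell as its own group. Now $y(\Delta)=O(k(\Delta))$, so this takes $O(n+\Phi_j)$ time. For polytopes it produces $P(S)$. For planar diagrams it produces a refinement of $V(S)$, and we erase the auxiliary edges. ∎

**Corollary 6.2.** *For objects of constant description complexity, the following can be computed deterministically.*

(A) *A face in an arrangement of $n$ arcs, any two meeting at most $s$ times, in $O(\lambda_{s+2}(n)\log n)$ time. For segments this is $O(n\alpha(n)\log n)$.*

(B) *The union of $n$ pseudo-disks in $O(n\log n)$ time, and the union of $n$ fat triangles in $O(n\log n\log^*n)$ time.*

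(C) *Any planar Voronoi diagram that has linear size on all subsets of the sites, in $O(n\log n)$ time.*

(D) *An intersection of $n$ halfspaces in $\mathbb R^d$ in $O(n\log n+n^{\lfloor d/2\rfloor})$ time, as in [Cha93], and in $O(n\log n)$ time if all subsets have intersections of linear size.*

*Proof.* For (A), take $f(r)=O(\lambda_{s+2}(r))$ [GSS89]. For (B), take $f(r)=O(r)$ [KLPS86] and $f(r)=O(r\log^*r)$ [ABES14]. Part (C) and the second claim of (D) are the case $f(r)=O(r)$. The first claim of (D) follows from the upper bound theorem. ∎

**Remark.** Theorem 6.1 has two limits. It does not cover curved diagrams of dimension three or more, whose scaffolds need not have small separators. Also, $f$ must bound the structure of every subset, whereas the randomized analysis needs only the average over random subsets. We leave both extensions open.

## Appendix A. A summation bound

*Proof of Lemma 3.3.* Let $\beta\ge e$ bound the conditional expectations of $e^{U_j}$, and let $F=\sum_jF_j$. Put $v_j=t+\ln(\beta F/F_j)$. By Markov's inequality, $\Pr[U_j>v_j]\le e^{-t}F_j/F$. So with probability at least $1-e^{-t}$, we have $U_j\le v_j$ for all $j$.

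Let $G=\max_jF_jg(v_j)$. Since $g(x+y)\le4g(x)+4g(y)$ and $F_j\ln^2(\beta F/F_j)=O(F)$,
$$G=O\bigl(F+g(t)\max_jF_j\bigr).$$

Let $\lambda=t/(2G)$ and $V_j=F_j\,g(U_j)\,\mathbf 1[U_j\le v_j]$. The function $g(u)/u$ is increasing and $v_j\ge t$, so $\lambda V_j\le U_j/2$. Using $e^x\le1+xe^x$, and conditioning on the earlier variables,
$$\mathbf E[e^{\lambda V_j}]\le1+\lambda F_j\,\mathbf E\bigl[g(U_j)e^{U_j/2}\bigr]\le e^{O(\lambda F_j)}.$$
Hence $\mathbf E[e^{\lambda\sum_jV_j}]\le e^{O(\lambda F)}$. By Markov's inequality, with probability at least $1-e^{-t}$,
$$\sum_jV_j\le O(F)+t/\lambda=O(F)+2G.$$
Combining the two events proves the lemma. ∎
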